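# THE SHATTERING DIMENSION AND THE K-CONVEXITY CONSTANT OF A NORMED SPACE

Claude

*Autonomous unpublished manuscript*

We show that the K-convexity constant of a Banach space is at most a constant multiple of the square root of the shattering dimension of its dual unit ball, at any fixed scale. Equivalently, every space $X$ contains almost isometric copies of $\ell_1^k$ with $k$ proportional to $K(X)^2$. This is an optimal quantitative form of Pisier's K-convexity theorem, whose known proofs lose an exponential. The argument is elementary and avoids complex analysis. We also prove that, in every Banach space, the Rademacher projection in $n$ variables has norm equivalent to $\min\{\sqrt n,K(X)\}$. Finally, we find the optimal order of the sector of holomorphy in Pisier's theorem on convolution semigroups.

**1. Introduction.** The shattering dimension of a class of functions is the number of points on which the class can oscillate freely with a prescribed amplitude. For uniformly bounded classes, its finiteness at every scale characterizes the uniform law of large numbers. This article is concerned with what its *size* says about a class of linear functionals.

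DEFINITION 1.1. Let $F$ be a class of real functions on $\Omega$. Points $x_1,\dots,x_k\in\Omega$ are $\varepsilon$-shattered by $F$ if there are levels $s_1,\dots,s_k$ such that for every $\sigma\in\{-1,1\}^k$, some $f\in F$ satisfies $\sigma_i(f(x_i)-s_i)\ge\varepsilon$ for all $i$. The supremum of such $k$ is denoted by $\mathrm{VC}(\varepsilon,F,\Omega)$. For a Banach space $X$ we abbreviate
$$\mathrm{VC}(\varepsilon,X)=\mathrm{VC}(\varepsilon,B_{X^*},B_X).$$

Mendelson and Schechtman [14] showed that $x_1,\dots,x_k\in B_X$ are $\varepsilon$-shattered by $B_{X^*}$ exactly when
$$\Big\|\sum_i a_ix_i\Big\|\ge\varepsilon\sum_i|a_i|\qquad\text{for all }a\in\mathbb R^k. \tag{1.1}$$
They deduced that, in infinite dimension, the rate of growth of $\mathrm{VC}(\varepsilon,X)$ is determined by the type of $X$. They also pointed out that their lower bound has no evident finite-dimensional counterpart. The same parameter governs classification with a margin [1].

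In finite dimension all shattering dimensions are finite, so the question is which geometric constants they control, and how well. We answer it for the constant which governs the duality between type and cotype, the $MM^*$ estimate and the existence of complemented Euclidean subspaces.

DEFINITION 1.2. Let $D_n=\{-1,1\}^n$ carry the uniform probability measure. The Rademacher projection of $f:D_n\to X$ is
$$R_1f(a)=\sum_{i=1}^n a_i\,\mathbb E_b\,b_if(b).$$
Let $K_n(X)$ be its norm on $L_2(D_n;X)$. The K-convexity constant of $X$ is $K(X)=\sup_nK_n(X)$.

The notion is due to Maurey and Pisier [13]. The central result about it is the following theorem of Pisier, stated here in the language of shattering.

THEOREM 1.3 ([16]). *$K(X)$ is finite if and only if $X$ has nontrivial type, that is, if and only if $\mathrm{VC}(\varepsilon,X)$ is finite for every $\varepsilon>0$.*

The proofs of Theorem 1.3 known to us (see also [10, 12]) first use results of Beurling [3] and Kato [11] to extend the heat semigroup of the cube holomorphically to a sector $|\arg z|\le\theta$. They then recover $R_1$ as a Fourier coefficient on a vertical segment of length $2\pi$ inside that sector. The second step costs a factor $\exp(\pi/\tan\theta)$. For $X=L_q$ with $q$ large, the shattering dimension at scale $1/2$ is of order $q$, and $\theta$ is at most of order $q^{-1/2}$ [7, 20]. Thus this route cannot give a bound better than $\exp(c\sqrt{\mathrm{VC}(1/2,X)})$.

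Good bounds are classical under stronger hypotheses. One has $K(X)\le CT_2(X)$ in terms of the type 2 constant, and Pisier proved that $K(X)\le C\log(1+\dim X)$ (see [10, 12, 17]). The latter is sharp by an example of Bourgain [4]. A recent qualitative criterion of a different kind is [15]: a space with the approximation property is K-convex if it and its dual have finite cotype. We know of no earlier polynomial bound on $K(X)$ in terms of the shattering dimension, or in terms of the type $p$ constant for any $p<2$.

Our main result, Theorem 4.3, is that for every Banach space $X$ and every $0<\varepsilon<1$,
$$K(X)\le \frac{C}{1-\varepsilon}\,\log\Big(\frac e{1-\varepsilon}\Big)\,\sqrt{\mathrm{VC}(\varepsilon,X)}. \tag{1.2}$$
In other words, $X$ contains a $(1/\varepsilon)$-isomorphic copy of $\ell_1^k$ with $k\ge c_\varepsilon K(X)^2$. The square root is optimal for each $\varepsilon$, and the dependence on $\varepsilon$ as $\varepsilon\to1$ is optimal up to the logarithm. For spaces of type $p$ we obtain $K(X)\le C_pT_p(X)^{p'/2}$, and the exponent $p'/2$ is optimal for every $1<p\le2$.

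The same method determines the whole sequence $K_n(X)$. In Theorem 3.6 we prove that for every $X$ and every $n$,
$$\frac1{156}\min\{\sqrt n,K(X)\}\le K_n(X)\le\min\{\sqrt n,K(X)\}. \tag{1.3}$$
So the Rademacher projection grows at the fastest possible rate until it saturates, and no intermediate growth occurs in any Banach space.

The idea is to study the noise operator $\sum_jw^jR_j$, where $R_j$ is the projection onto Walsh functions of degree $j$, at the scale $w\sim1/K_n(X)$. The norm of $R_1$ bounds the norms of all the $R_j$. At this scale the linear term therefore dominates the odd part of the operator, and has norm of order one. A coupling by majority vote turns this into the shattering of about $w^{-2}$ points.

Section 3 contains this argument, which already proves Theorem 1.3, and the proof of (1.3). In Section 4 we prove (1.2), discuss its sharpness and give applications. One of them is that, under a cotype assumption, the exponential relation between primal and dual shattering dimensions becomes polynomial. Section 5 treats convolution semigroups.

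**2. Preliminaries.** The letters $c,C$ stand for positive absolute constants, which may differ between occurrences. Banach spaces are nonzero and real; a complex space is regarded as a real one, except when we discuss holomorphy. We write $p'$ for the exponent conjugate to $p$, and $(\sigma_i)$ for independent uniform signs. By Hölder's inequality and the bound $\mathbb E(\sum_{i\le k}\sigma_i)^4\le3k^2$,
$$\rho_k:=\frac1k\,\mathbb E\Big|\sum_{i=1}^k\sigma_i\Big|\ \ge\ \frac1{\sqrt{3k}}. \tag{2.1}$$

2.1. *Rademacher averages and shattering.* Type and cotype constants are defined with second moments. Thus $T_p(X)$ and $C_q(X)$ are the best constants in
$$C_q(X)^{-1}\Big(\sum\|x_i\|^q\Big)^{1/q}\le\Big(\mathbb E\Big\|\sum\sigma_ix_i\Big\|^2\Big)^{1/2}\le T_p(X)\Big(\sum\|x_i\|^p\Big)^{1/p}.$$
We use the standard facts $K(X^*)=K(X)$ and $T_{q'}(X^*)\le K(X)C_q(X)$; see [10, 12].

DEFINITION 2.1. Let $\beta_k(X)$ be the smallest $\beta$ such that for all $x_1,\dots,x_k\in X$,
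$$\mathbb E\Big\|\sum_{i=1}^k\sigma_ix_i\Big\|^2\le\beta^2\,k\sum_{i=1}^k\|x_i\|^2.$$

Clearly $\beta_k(X)\le1$. By Fubini's theorem, $\beta_k(L_2(\mu;X))=\beta_k(X)$. By Hölder's inequality,
$$\beta_k(X)\le T_p(X)\,k^{-1/p'}. \tag{2.2}$$
If $k$ points are $\varepsilon$-shattered, then (1.1) gives $\varepsilon\le\beta_k(X)$. Hence, as in [14],
$$\mathrm{VC}(\varepsilon,X)\le(T_p(X)/\varepsilon)^{p'}. \tag{2.3}$$

In the other direction we need the almost isometric case of Elton's theorem [6]. We include its short proof in order to keep track of the constants.

LEMMA 2.2. *Let $0<\eta<1$ and $k\ge11$. If $\beta_k(X)>1-\eta/2400$, then $\mathrm{VC}(1-\eta,X)>k/4$.*

PROOF. Put $\delta=\eta/2400$. Choose $x_1,\dots,x_k$ with $\sum\|x_i\|^2=k$ and $\mathbb E\|\sum\sigma_ix_i\|^2\ge(1-\delta)^2k^2$. Since $\|\sum\sigma_ix_i\|\le\sum\|x_i\|\le k$, we have
$$(1-2\delta)k\le\mathbb E\Big\|\sum\sigma_ix_i\Big\|\le\sum\|x_i\|\le k.$$
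It follows that $\sum(\|x_i\|-1)^2\le4\delta k$. So at most $16\delta k$ of the vectors have norm less than $1/2$.

Let $u_i=x_i/\|x_i\|$, with $u_i=0$ if $x_i=0$, and let $x_\sigma^*\in B_{X^*}$ norm $\sum\sigma_ix_i$. The quantity
$$\sum_i\|x_i\|\big(1-\sigma_ix^*_\sigma(u_i)\big)=\sum_i\|x_i\|-\Big\|\sum_i\sigma_ix_i\Big\|$$
is a sum of nonnegative terms and has mean at most $2\delta k$. It is therefore at most $4\delta k$ for at least half of the $\sigma$'s. For each of these, the set $B_\sigma=\{i:\sigma_ix_\sigma^*(u_i)<1-\eta\}$ has at most $16\delta k+8\delta k/\eta\le k/100$ elements.

There are at most $2^{0.081k}$ sets of that size. Hence one set $B$ equals $B_\sigma$ for at least $2^{0.919k-1}$ choices of $\sigma$. These have at least $2^{0.909k-1}$ distinct restrictions to $B^c$, and
$$2^{0.909k-1}>2^{0.812k}\ge\sum_{j\le k/4}\binom kj.$$
By the Sauer–Shelah lemma [18, 19], the restrictions realize all sign patterns on some $J\subset B^c$ with $|J|>k/4$. The points $(u_i)_{i\in J}$ are then $(1-\eta)$-shattered, with all levels equal to zero. $\square$

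2.2. *The noise operator.* Let $R_j$ be the projection of $L_2(D_n;X)$ onto the span of the Walsh functions of degree $j$, and set
$$P_w=\sum_{j=0}^nw^jR_j.$$
Let $|w|\le1$. Suppose that $Y,Z$ are uniform on $D_n$ and that the pairs of their coordinates are independent, each with correlation $w$. Then
$$\mathbb E[f(Y)\mid Z]=P_wf(Z). \tag{2.4}$$
In particular $\|P_w\|\le1$.

For $B\subset\{1,\dots,n\}$, let $P_w^B$ and $R_1^B$ be the corresponding operators acting only on the variables in $B$. By Fubini's theorem, a linear combination of the $P_w^B$ has the same norm as that combination of the $P_w$ on $L_2(D_{|B|};X)$. In particular $\|R_1^B\|\le K_n(X)$.

**3. The Rademacher projection at its natural scale.** We begin with an identity based on random partitions, a standard device in decoupling [5]. Assign each $i\le n$, independently and uniformly, to one of $m$ blocks $B_1,\dots,B_m$. Then
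$$P_{(w_1+\dots+w_m)/m}=\mathbb E\,P^{B_1}_{w_1}\cdots P^{B_m}_{w_m}. \tag{3.1}$$
Indeed, the right-hand side multiplies a Walsh function of degree $j$ by a product of $j$ independent variables, each uniform on the list $w_1,\dots,w_m$.

LEMMA 3.1. *For every $m\ge1$, $\ m!\,\|R_m\|\le(mK_n(X))^m$.*

PROOF. Differentiate (3.1) once in each $w_s$ at the origin. This gives $m!\,m^{-m}R_m=\mathbb E\,R_1^{B_1}\cdots R_1^{B_m}$. $\square$

Thus the first derivative of $w\mapsto P_w$ at zero controls all the others. We record the consequence in a form which will also be used in Section 5.

DEFINITION 3.2. Let $\phi$ be given by an everywhere convergent power series in a real variable, with coefficients in a Banach space. We call $\phi$ *regular with slope $M$* if
$$\sup_{|w|\le1}\|\phi(w)\|\le1,\qquad\|\phi'(0)\|=M,\qquad\|\phi^{(j)}(0)\|\le(jM)^j\quad(j\ge1).$$
Its odd part is $\phi_o(w)=\frac12(\phi(w)-\phi(-w))$.

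By Lemma 3.1, $w\mapsto P_w$ is regular with slope $K_n(X)$.

LEMMA 3.3. *If $\phi$ is regular with slope $M$, then for $|w|\le1$,*
$$\|\phi_o(w)-w\phi'(0)\|\le252\,(M|w|)^3. \tag{3.2}$$
*In particular, $\|\phi_o(w)\|\ge M|w|/2$ if $|w|\le1$ and $M|w|\le1/23$.*

PROOF. Let $u=M|w|$. If $u\le1/6$, then $j^j/j!\le e^j$ bounds the left-hand side of (3.2) by
$$\sum_{j\ge3,\ j\text{ odd}}(eu)^j\le26u^3.$$
If $u>1/6$, the left-hand side is at most $1+u\le252u^3$. The last assertion holds because $252/23^2<1/2$. $\square$

Next we bound differences of noise operators by Rademacher averages. The construction below is a finite version of the central limit argument behind the inequality $K(X)\le CT_2(X)$.

LEMMA 3.4. *Let $w\in\mathbb R$ and $\rho\ge0$ satisfy $|w|+\rho/\rho_k\le1$. On a finite probability space there are uniform signs $y_1,\dots,y_k$ and $(z_\sigma)_{\sigma\in D_k}$ such that*
$$\mathbb E\,y_iz_\sigma=w+\sigma_i\rho\qquad\text{for all }i\text{ and }\sigma. \tag{3.3}$$
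*Consequently, for every $n$, the following holds on $L_2(D_n;X)$:*
$$\|P_{w+\rho}-P_{w-\rho}\|\le2\beta_k(X). \tag{3.4}$$

PROOF. Let $\xi$ be a uniform sign, and choose independently among three alternatives.

1. With probability $|w|$, set $y_i=\xi$ and $z_\sigma=\operatorname{sign}(w)\xi$.
2. With probability $\rho/\rho_k$, let the $y_i$ be independent of each other and of $\xi$. Set $z_\sigma=\operatorname{sign}(\sum_i\sigma_iy_i)$, using $\xi$ to break ties.
3. Otherwise, take the $y_i$ as in 2 and set $z_\sigma=\xi$.

In each case all the variables are uniform signs. By symmetry, in the second case $\mathbb E\,\sigma_iy_iz_\sigma=\rho_k$. This proves (3.3).

Take $n$ independent copies of this construction as the coordinates of random points $Y_1,\dots,Y_k$ and $Z_\sigma$ of $D_n$. Now let $\sigma$ be uniform and independent of all these points, and put $Z=Z_\sigma$. Given $\sigma$, the point $Z$ is uniform, so $Z$ is independent of $\sigma$. By (2.4),
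$$\mathbb E[f(Y_i)\mid\sigma,Z]=P_{w+\sigma_i\rho}f(Z).$$
Therefore
$$\mathbb E\Big[\sum_{i=1}^k\sigma_if(Y_i)\ \Big|\ Z\Big]=\frac k2\,(P_{w+\rho}-P_{w-\rho})f(Z).$$
The $Y_i$ are independent of $\sigma$. Hence Jensen's inequality and Definition 2.1 bound the $L_2$ norm of the left-hand side by $\beta_k(X)\,k\,\|f\|_2$. $\square$

PROPOSITION 3.5. *If $k<176\,K(X)^2$, then $\beta_k(X)\ge1/46$.*

PROOF. Choose $n$ so that $M=K_n(X)$ satisfies $k\le176M^2$, and let $\rho=1/(23M)$. By (2.1), $\rho\le\rho_k$. Lemmas 3.3 and 3.4 give
$$\frac1{46}\le\frac12\|P_\rho-P_{-\rho}\|\le\beta_k(X).\qquad\square$$

By (2.2), Proposition 3.5 contains the hard direction of Theorem 1.3: if $K(X)=\infty$, then $X$ has no type $p>1$.

We now turn to (1.3).

THEOREM 3.6. *For every Banach space $X$ and all $n,N\ge1$,*
$$K_n(X)\ge K_N(X)-\frac{756\,K_N(X)^3}{n}. \tag{3.5}$$
*Moreover,*
$$\frac1{156}\min\{\sqrt n,K(X)\}\le K_n(X)\le\min\{\sqrt n,K(X)\}.$$

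PROOF. Let $P_w$ and $R_1$ act on $L_2(D_N;X)$, and let $S$ be a sum of $n$ independent signs. We claim that the operator $U=\mathbb E[S\,P_{S/n}]$ satisfies
$$\|U\|\le K_n(X). \tag{3.6}$$

Fix $f:D_N\to X$. Let $y$ be uniform on $D_N$, and let $I_1,\dots,I_N$ be independent and uniform on $\{1,\dots,n\}$, independently of $y$. For $a\in D_n$ set
$$Y_a=(y_la_{I_l})_{l\le N},\qquad F(a)=f(Y_a).$$
Each $Y_a$ is uniform on $D_N$. For every value of $(y,I)$, the Rademacher projection of the function $F$ on $D_n$ is
$$H(b)=\mathbb E_a\langle a,b\rangle F(a).$$
By Fubini's theorem, $\mathbb E_{y,I}\mathbb E_b\|H(b)\|^2\le K_n(X)^2\|f\|_2^2$.

For fixed $a$ and $b$, the pairs of coordinates of $Y_a$ and $Y_b$ are independent, each with correlation $\langle a,b\rangle/n$. So for each fixed $b$, (2.4) gives
$$\mathbb E[H(b)\mid Y_b]=\mathbb E_a\langle a,b\rangle\,P_{\langle a,b\rangle/n}f(Y_b)=Uf(Y_b).$$
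Jensen's inequality now proves (3.6).

Put $M=K_N(X)$. Since $S$ is symmetric, $P_{S/n}$ can be replaced by its odd part in the definition of $U$. Since $\mathbb ES^2=n$, (3.2) yields
$$\|U-R_1\|\le252\,M^3\,\frac{\mathbb ES^4}{n^3}\le\frac{756M^3}n.$$
This proves (3.5). In particular,
$$K_N(X)\le\sqrt n/39\quad\Longrightarrow\quad K_n(X)\ge K_N(X)/2. \tag{3.7}$$

If $K(X)\le\sqrt n/39$, then (3.7) gives $K_n(X)\ge K(X)/2$. Otherwise, let $N$ be the first integer with $K_N(X)>\sqrt n/39$. If $N=1$, then $K_n(X)\ge K_1(X)>\sqrt n/39$. If $N>1$, separating the last variable shows that
$$K_N(X)\le K_{N-1}(X)+1\le2K_{N-1}(X).$$
Thus $\sqrt n/78\le K_{N-1}(X)\le\sqrt n/39$, and (3.7) gives $K_n(X)\ge\sqrt n/156$.

Finally, the Rademacher projection on $D_n$ is convolution with a kernel of $L_1$ norm $\mathbb E|S|\le\sqrt n$. This gives the upper bound. $\square$

A function on $D_n$ takes at most $2^n$ values. Hence Theorem 3.6 has the following consequence, which complements the bound $K(E)\le C\log(1+\dim E)$.

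COROLLARY 3.7. *For every $n$, every Banach space $X$ has a subspace $E$ with $\dim E\le2^n$ and $K(E)\ge c\min\{\sqrt n,K(X)\}$.*

**4. Shattering and K-convexity.** Proposition 3.5 can be applied once $\beta_k(X)$ is small. To reach all scales $\varepsilon<1$ without losing a power of $k$, we must work with the weaker assumption that $\beta_k(X)$ is slightly below one. We amplify this small gain by passing to differences of high order.

The principle that small high-order differences force regularity goes back to Beurling [3]. We implement it with the averaging of central differences used in the Jackson–Stechkin inequality; see [9]. Write
$$\Delta_t^{2l}\phi(w)=\sum_{j=-l}^l(-1)^j\binom{2l}{l+j}\phi(w+jt).$$
This difference is even in $t$, and
$$(-1)^l\Delta^{2l}_{\rho/l}\phi(w)=\sum_{\tau\in D_{2l}}\tau_1\cdots\tau_{2l}\ \phi\Big(w+\rho\,\frac{\tau_1+\dots+\tau_{2l}}{2l}\Big). \tag{4.1}$$

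LEMMA 4.1. *Let $\phi$ be regular with slope $M$, and let $0<r\le1/2$ and $0<\delta<1$. Assume that*
$$\|\Delta^{2l}_{\rho/l}\phi(w)\|\le(2-2\delta)^{2l}\qquad\text{for all }l\ge1,\ |w|\le1/2,\ 0\le\rho\le r. \tag{4.2}$$
*Then*
$$M\le\frac{C}{r\delta}\log\frac e\delta.$$

PROOF. Let $l=\lceil10\delta^{-1}\log(e/\delta)\rceil$, so that $(2l+1)(1-\delta)^{2l}\le1/100$. Put $h=r/l$. Fix, once and for all, a smooth even probability density $\psi$ supported in $[-1,1]$. For $|w|\le1/2$ define
$$E(w)=\binom{2l}{l}^{-1}\int\Delta^{2l}_{ht}\phi(w)\,\psi(t)\,dt,\qquad G(w)=\phi(w)-E(w).$$
Since $\binom{2l}l\ge4^l/(2l+1)$, assumption (4.2) gives $\|E(w)\|\le1/100$.

We claim that $\|G'(w)\|\le C/h$. Set $b_j=\binom{2l}{l+j}/\binom{2l}l$, so that $1\ge b_1\ge\dots\ge b_l>0$. Expanding the difference,
$$G'(w)=-2\sum_{j=1}^l(-1)^jb_jV(jh),\qquad\text{where}\quad V(s)=\int\phi'(w+st)\psi(t)\,dt.$$
Integration by parts gives
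$$V(s)=-\frac1s\int\phi(w+st)\psi'(t)\,dt,\qquad V'(s)=\frac1{s^2}\int\phi(w+st)\,(t\psi(t))''\,dt.$$
For $0<s\le r$, all arguments of $\phi$ lie in $[-1,1]$. Hence $\|V(s)\|\le C/s$ and $\|V'(s)\|\le C/s^2$. Pairing consecutive terms, we get for every $J\le l$
$$\Big\|\sum_{j=1}^J(-1)^jV(jh)\Big\|\le\int_h^r\|V'(s)\|\,ds+\|V(Jh)\|\le\frac Ch.$$
The claim follows by Abel summation against the decreasing sequence $(b_j)$.

We conclude that
$$\|\phi_o(w)\|\le\frac1{100}+\frac{Cl|w|}r\qquad(|w|\le1/2).$$
If $M<1$ there is nothing to prove. Otherwise take $w=1/(23M)$. By Lemma 3.3, the left-hand side is then at least $1/46$. Hence $M\le Cl/r$. $\square$

THEOREM 4.2. *If $\beta_k(X)\le1-\delta$ for some $k$ and some $0<\delta<1$, then*
$$K(X)\le\frac{C\sqrt k}{\delta}\log\frac e\delta.$$

PROOF. Fix $n$. Let $\phi(w)=P_w$ on $L_2(D_n;X)$, and let $r=\rho_k/2$. Suppose that $|w|\le1/2$ and $0\le\rho\le r$. By (4.1), and by (3.1) with $m=2l$,
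$$(-1)^l\Delta^{2l}_{\rho/l}\phi(w)=\mathbb E\prod_{s=1}^{2l}\big(P^{B_s}_{w+\rho}-P^{B_s}_{w-\rho}\big).$$
By (3.4), each factor has norm at most $2-2\delta$. So (4.2) holds. Lemma 4.1 and (2.1) give the required bound for $K_n(X)$, uniformly in $n$. $\square$

THEOREM 4.3. *There is an absolute constant $C$ such that the following hold for every Banach space $X$.*

1. *For every $0<\varepsilon<1$,*
$$K(X)\le\frac C{1-\varepsilon}\,\log\Big(\frac e{1-\varepsilon}\Big)\,\sqrt{\min\{\mathrm{VC}(\varepsilon,X),\mathrm{VC}(\varepsilon,X^*)\}}.$$

2. *For every $1<p\le2$,*
$$K(X)\le C\,p'\log(ep')\,T_p(X)^{p'/2}.$$

PROOF. Let $d=\mathrm{VC}(\varepsilon,X)$. Then $d\ge1$, and we may assume that $d$ is finite. Lemma 2.2 with $k=11d$ shows that
$$\beta_{11d}(X)\le1-\frac{1-\varepsilon}{2400}. \tag{4.3}$$
Apply Theorem 4.2. The same argument applies to $X^*$, and $K(X^*)=K(X)$. This proves the first part.

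For the second part take $k=\lceil eT_p(X)^{p'}\rceil$. By (2.2), $\beta_k(X)\le e^{-1/p'}\le1-1/(2p')$, and Theorem 4.2 applies again. $\square$

4.1. *Sharpness.* Let $Y_m=\ell_\infty(D_m)$, with $m\ge2$. For $a\in\mathbb R^k$, treat the $m$ largest coordinates by the triangle inequality and the rest by Khintchine's inequality. This gives
$$\Big\|\sum\sigma_ia_i\Big\|_{L_m}\le2m^{1/p'}\|a\|_p\qquad(1\le p\le2).$$
The $\ell_m$ and $\ell_\infty$ norms in dimension $2^m$ differ by a factor of at most 2. Hence Minkowski's inequality and (2.3) yield
$$T_p(Y_m)\le4m^{1/p'},\qquad\mathrm{VC}(\varepsilon,Y_m)\le16m/\varepsilon^2. \tag{4.4}$$

On the other hand, define $f:D_m\to Y_m$ by $f(a)(t)=\operatorname{sign}\langle a,t\rangle$. Then $\|f(a)\|\le1$, while
$$\|R_1f(a)\|\ge R_1f(a)(a)=m\rho_m.$$
So $K(Y_m)\ge\sqrt{m/3}$. It follows that *the square root in part 1 of Theorem 4.3 is optimal for every $\varepsilon$, and the exponent $p'/2$ in part 2 is optimal for every $p$.*

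By duality, $K(\ell_1^{2^m})\ge\sqrt{m/3}$. Together with (1.1) and Theorem 4.3, this gives for every $X$
$$c\sqrt{\log\mathrm{VC}(1/2,X)}\le K(X)\le C\sqrt{\mathrm{VC}(1/2,X)}.$$
Both ends are attained up to constants. The upper one is attained by $Y_m$. The lower one is attained by $Y_m^*$, as one sees by applying the upper bound to $Y_m$.

The factors $1/\delta$, $1/(1-\varepsilon)$ and $p'$ are necessary as well. Let $X$ be one of Bourgain's $n$-dimensional spaces with $K(X)\ge c\log n$ [4], where $n$ is large. Interpolate its complexification, by the complex method and with parameter $\theta=1/\log n$, with a Hilbert norm that is $C\sqrt n$-equivalent to it. The resulting norm is $C$-equivalent to that of the complexification. So the interpolation space $X_\theta$ satisfies $K(X_\theta)\ge c/\theta$.

Interpolating the defining inequalities gives $\beta_2(X_\theta)\le2^{-\theta/2}$, and $T_p(X_\theta)=1$ for $p'=2/\theta$. In particular, $\mathrm{VC}(\varepsilon,X_\theta)=1$ for $\varepsilon>2^{-\theta/2}$. We do not know whether the remaining logarithmic factors in Theorems 4.2 and 4.3 can be removed.

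4.2. *Applications.* For binary classes, the dual VC dimension can be exponential in the primal one [2]. The same happens for linear functionals, as the pair $Y_m,Y_m^*$ shows. Finite cotype excludes this behavior.

COROLLARY 4.4. *Let $X$ have cotype $q<\infty$, and let $d=\mathrm{VC}(1/2,X)$. Then for every $\varepsilon>0$,*
$$T_{q'}(X^*)\le C\,C_q(X)\sqrt d,\qquad\mathrm{VC}(\varepsilon,X^*)\le\Big(\frac{C\,C_q(X)}{\varepsilon}\Big)^qd^{q/2}.$$
*If $x_1^*,\dots,x_N^*$ are independent and identically distributed Bochner measurable vectors in $B_{X^*}$, then*
$$\mathbb E\sup_{x\in B_X}\Big|\frac1N\sum_{i=1}^Nx_i^*(x)-\mathbb E\,x_1^*(x)\Big|\le\frac{C\,C_q(X)\sqrt d}{N^{1/q}}.$$

PROOF. The first estimate follows from $T_{q'}(X^*)\le K(X)C_q(X)$ and Theorem 4.3. The second then follows from (2.3), and the third by symmetrization. $\square$

For a symmetric convex body $L\subset\mathbb R^n$, let $M(L)$ and $M^*(L)$ be the averages over the Euclidean sphere of its norm and of the dual norm. Figiel and Tomczak-Jaegermann [8] proved that the unit ball of every finite-dimensional space $X$ has a linear image $L$ with $M(L)M^*(L)\le CK(X)$. Theorem 4.3 therefore gives a dimension-free $MM^*$ estimate.

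COROLLARY 4.5. *The unit ball of every finite-dimensional space $X$ has a linear image $L$ such that*
$$M(L)M^*(L)\le C\sqrt{\min\{\mathrm{VC}(1/2,X),\mathrm{VC}(1/2,X^*)\}}.$$

For the space $\ell_2(X)$, the lower bound on the shattering dimension extends to all small scales.

PROPOSITION 4.6. *For every Banach space $X$ and every $0<\varepsilon\le1/100$,*
$$\frac{K(X)^2}{96\,\varepsilon^2}\le\mathrm{VC}(\varepsilon,\ell_2(X))\le\frac{T_2(X)^2}{\varepsilon^2}.$$

PROOF. The upper bound is (2.3), since $T_2(\ell_2(X))=T_2(X)$.

For the lower bound, fix $n$ and set $M=K_n(X)$ and $\rho=4\varepsilon/M$. By Lemma 3.3, there are $f\in L_2(D_n;X)$ and $g\in L_2(D_n;X^*)$ of norm one with
$$\tfrac12\langle g,(P_\rho-P_{-\rho})f\rangle\ge\varepsilon.$$
Let $k=\lfloor1/(3\rho^2)\rfloor$. Then $k\ge M^2/(96\varepsilon^2)$ and $\rho\le\rho_k$. Take $Y_i$ and $Z_\sigma$ from the proof of Lemma 3.4, with $w=0$, and let $\mu$ be the underlying finitely supported probability measure.

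The vectors $f(Y_i)$ lie in the unit ball of $L_2(\mu;X)$, which embeds isometrically in $\ell_2(X)$. The functional $g(Z_\sigma)$ has norm one and takes the value $\langle g,P_{\sigma_i\rho}f\rangle$ at $f(Y_i)$. So these $k$ vectors are $\varepsilon$-shattered, with common level $\frac12\langle g,(P_\rho+P_{-\rho})f\rangle$. Now let $n\to\infty$. $\square$

**5. Convolution semigroups.** Pisier [16] also proved that symmetric convolution semigroups on abelian groups are holomorphic on $L_2(G;X)$ when $X$ has nontrivial type. The coupling of Lemma 3.4 gives this with a sector of the optimal order.

Let $G$ be a locally compact abelian group, and let $\pi$ be a strongly continuous representation of $G$ by linear isometries of a complex Banach space $Y$. For a symmetric Radon probability measure $\nu$ on $G$, put
$$A=I-\int\pi(s)\,d\nu(s),\qquad S_z=e^{-zA}.$$
For $t\ge0$, the operator $S_t$ is an average of isometries, and hence a contraction.

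THEOREM 5.1. *If $\beta_k(Y)\le1-\delta$ with $0<\delta<1$, then*
$$\sup_{t>0}t\|AS_t\|\le\Lambda:=\frac{C\sqrt k}\delta\log\frac e\delta,$$
*and $\|S_z\|\le2$ whenever $|\operatorname{Im}z|\le\operatorname{Re}z/(2e\Lambda)$. In particular, for $Y=X$ or $Y=L_2(\mu;X)$, one may take $\Lambda=C\sqrt{\mathrm{VC}(1/2,X)}$.*

PROOF. We first show that if $u>0$, $\rho\ge0$ and $|w|+\rho/\rho_k\le1$, then
$$\|S_{u(1-w-\rho)}-S_{u(1-w+\rho)}\|\le2\beta_k(Y). \tag{5.1}$$
Let $L$ be a Poisson variable of mean $2u$, and let $s_1,s_2,\dots$ have law $\nu$. For each $j$, let $(y_{i,j},z_{\sigma,j})$ be a copy of the system of signs in Lemma 3.4. All these objects are taken to be independent. Define elements of $G$ by
$$a_i=\sum_{j\le L}\frac{1+y_{i,j}}2\,s_j,\qquad b_\sigma=\sum_{j\le L}\frac{1+z_{\sigma,j}}2\,s_j.$$
The $j$th term of $a_i-b_\sigma$ is $\pm s_j$ when $y_{i,j}\ne z_{\sigma,j}$, and is zero otherwise. The first event has probability $(1-w-\sigma_i\rho)/2$. Since $\nu$ is symmetric,
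$$\mathbb E\,\pi(a_i-b_\sigma)=S_{u(1-w-\sigma_i\rho)}.$$
Averaging also over an independent uniform $\sigma$, we get for $x\in Y$
$$\frac k2\big(S_{u(1-w-\rho)}-S_{u(1-w+\rho)}\big)x=\mathbb E\,\pi(-b_\sigma)\sum_{i=1}^k\sigma_i\pi(a_i)x.$$
The operators $\pi(\cdot)$ are isometries, and the $a_i$ do not depend on $\sigma$. So the right-hand side has norm at most $\beta_k(Y)k\|x\|$. This proves (5.1).

Fix $t_1>0$, and let $M=\max_{0\le t\le t_1}t\|AS_t\|$. We may assume that $M>0$; let $t_0$ be a point where the maximum is attained. The function $\phi(w)=S_{t_0(1-w)}$ is regular with slope $M$, because
$$\phi^{(j)}(0)=j^j\Big(\frac{t_0}jAS_{t_0/j}\Big)^j.$$
By (4.1) and the semigroup law, with $u=t_0/(2l)$,
$$(-1)^l\Delta^{2l}_{\rho/l}\phi(w)=\big(S_{u(1-w-\rho)}-S_{u(1-w+\rho)}\big)^{2l}.$$
Thus (5.1) gives (4.2) with $r=\rho_k/2$. Lemma 4.1 shows that $M\le\Lambda$, for every $t_1$.

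It follows that $\|A^jS_t\|\le(j\Lambda/t)^j$ for all $t>0$ and $j\ge1$. Expanding $S_z$ around $t=\operatorname{Re}z$ gives
$$\|S_z\|\le\sum_{j\ge0}\Big(\frac{e\Lambda|\operatorname{Im}z|}{\operatorname{Re}z}\Big)^j\le2$$
in the stated sector. The last assertion follows from (4.3) and $\beta_k(L_2(\mu;X))=\beta_k(X)$. $\square$

The sector does not depend on $\nu$, and it is invariant under rescaling of time. Therefore the bound extends to every weakly continuous convolution semigroup $(\mu_t)$ of symmetric probability measures. Indeed, take $\nu=\mu_h$. By Hille's exponential formula, $S_{t/h}\to\int\pi\,d\mu_t$ strongly as $h\to0$, and Vitali's theorem applies.

The order $\sqrt{\mathrm{VC}(1/2,Y)}$ cannot be improved. Let $D_m$ act by translation on the complex space $Y_m$, and let $\nu$ be uniform on the $m$ coordinate flips. Then $S_t=P_w$ with $w=e^{-2t/m}$, so that
$$tAS_t=w\log(1/w)\,\frac{d}{dw}P_w.$$
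On $Y_m$, the norm of $\frac d{dw}P_w$ is the $L_1$ norm of its convolution kernel. This equals
$$\mathbb E\Big|\sum_{i=1}^m\frac{\xi_i}{1+w\xi_i}\Big|,$$
where the $\xi_i$ are independent signs of mean $w$. At $w=1/2$ the summands are bounded and centered, with variance $4/3$. Hence $\sup_tt\|AS_t\|\ge c\sqrt m$, whereas $\mathrm{VC}(1/2,Y_m)\le Cm$ as in (4.4). By Cauchy's formula, any sector on which $\|S_z\|\le2$ then has aperture at most $C/\sqrt m$.
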